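\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amscd,mathtools,url}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Fb}{\overline{\mathbb F}_p}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Degrees of subvarieties via reduction modulo $p$]{Degrees of subvarieties of abelian varieties via reduction modulo $p$}
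\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Engel and Schreieder proved that if $m\cdot[\Theta]^k/k!$ is algebraic on a very general principally polarized abelian variety of dimension $g>k$, then every prime $p\leq (k+1)/2$ divides $m$.
We give a short proof which needs no matroids and no singular degenerations of abelian varieties, and which is independent of the work of Engel, de Gaay Fortman and Schreieder.
The obstruction is the class of a Koszul complex, which appears in the coherent cohomology of an explicit family of supersingular abelian varieties over $\PP^p$.
\end{abstract}

\maketitle

\section{Introduction}

A complex principally polarized abelian variety $(X,\Theta)$ of dimension $g$ carries the integral Hodge classes
$$
\theta_k=[\Theta]^k/k!\in H^{2k}(X,\Z).
$$
For very general $X$, every integral Hodge class of degree $2k$ is an integer multiple of $\theta_k$.
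Engel, de Gaay Fortman and Schreieder \cite{EGFS} discovered that no odd multiple is then algebraic, provided that $g\geq4$ and $2\leq k<g$.

In this note we give a short proof of the following theorem of Engel and Schreieder.

\begin{theorem}[{\cite[Theorem 1.1]{ES}}]\label{thm:main}
Let $1\leq k<g$, and let $Z$ be a subvariety, or any algebraic cycle, of class $m\cdot\theta_k$ on a very general complex principally polarized abelian variety of dimension $g$.
Then $m$ is divisible by every prime $p\leq (k+1)/2$.
\end{theorem}

By the prime number theorem, the least positive algebraic multiple of $\theta_k$ thus grows at least exponentially in $k$.
Lower bounds for effective curve classes go back to Debarre \cite{Debarre}, and the primes $2$ and $3$ were treated in \cite{EGFS} and \cite{EGFS-A6}.

The proof in \cite{ES} has two parts.
The first is \cite[Theorem 8.10]{EGFS}, which turns the problem into one about Albanese graphs of regular matroids.
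It rests on multivariable Mumford degenerations, on semistable resolutions of their base changes, and on quadratic splittings of matroids.
The second part solves the combinatorial problem for the complete graph $K_{2p+1}$ by constructing polynomial test functions.
We replace both parts by an argument in characteristic $p$, based on the following notion.

\begin{definition}
A {\rm retraction} for an abelian scheme $\pi\colon\cX\to B$ is a morphism
$$
R\pi_*\OO_\cX\longrightarrow R^1\pi_*\OO_\cX[-1]
$$
in the derived category of $B$ which induces the identity on the cohomology sheaf $\cH^1$.
\end{definition}

Our technical main result is the following example.

\begin{theorem}\label{thm:family}
For every prime $p$, there is a principally polarized abelian scheme $\cX\to\PP^p_{\Fb}$ of relative dimension $2p$ with the following property: for no proper surjective morphism of varieties $B\to\PP^p_{\Fb}$ does the base change $\cX_B\to B$ admit a retraction.
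\end{theorem}

The link to Theorem \ref{thm:main} is that curves produce retractions, because they have no coherent cohomology above degree one.

\begin{theorem}\label{thm:curves}
Let $g\geq 2$ and let $p$ be a prime.
Assume that $m\cdot\theta_{g-1}$ is algebraic on a very general complex principally polarized abelian variety of dimension $g$, for some $m$ prime to $p$.
Then every principally polarized abelian scheme of relative dimension $g$ over an $\Fb$-variety $S$ admits a retraction after base change along some proper surjective morphism of varieties $B\to S$.
\end{theorem}

We use four standard tools, each stated where it is needed: properness of the stack of stable maps, Chow's lemma, descent of line bundles along isogenies, and the cohomology of the Poincar\'e bundle.

Several ideas come from earlier work.
Splitting $H^1(X)$ off the cohomology of a curve is also the starting point of \cite{EGFS}, and the reduction to curves in dimension $2p$ is taken from \cite{ES}.
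Our family is a variant of Moret-Bailly's pencil of abelian surfaces \cite{MB}; see \cite{LO,RS} for other versions in higher dimension.
Petrov \cite{Petrov} showed that the coherent cohomology of an abelian variety with a group action can fail to decompose equivariantly in degree $p$, and our obstruction is modelled on his class $\alpha$.
The Frobenius argument which shows that the obstruction survives base change goes back to Hochster \cite{Hochster} and Smith \cite{Smith}; see \cite{Bhatt} for the general theory.

\section{Retractions via curves}

\subsection{The case of a family of nodal curves}

Let $\pi\colon\cX\to B$ be an abelian scheme over a noetherian base, with a principal polarization $\lambda\colon\cX\to\cX^\vee$.
The differential of $\lambda$ identifies $\Lie(\cX/B)=(\pi_*\Omega^1_{\cX/B})^\vee$ with $R^1\pi_*\OO_\cX$.

Let $\rho\colon\cC\to B$ be a flat proper family of connected nodal curves, and let $f\colon\cC\to\cX$ be a $B$-morphism.
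Pullback of forms gives a map $\pi_*\Omega^1_{\cX/B}\to\rho_*\Omega^1_{\cC/B}\to\rho_*\omega_{\cC/B}$.
By Serre duality and the above identification, its dual is a map $f_*\colon R^1\rho_*\OO_\cC\to R^1\pi_*\OO_\cX$.
We put
$$
\phi_f\coloneqq f_*\circ f^*\in\End(R^1\pi_*\OO_\cX).
$$
This is an endomorphism of a vector bundle, and its formation commutes with base change.

\begin{lemma}\label{lem:retraction}
If $\phi_f$ is invertible, then $\cX\to B$ admits a retraction.
\end{lemma}

\begin{proof}
Since $R^i\rho_*\OO_\cC=0$ for $i>1$, there is a truncation map $R\rho_*\OO_\cC\to R^1\rho_*\OO_\cC[-1]$.
The composition
$$
R\pi_*\OO_\cX\xrightarrow{\ f^*\ }R\rho_*\OO_\cC\longrightarrow R^1\rho_*\OO_\cC[-1]\xrightarrow{\ \phi_f^{-1}\circ f_*\ }R^1\pi_*\OO_\cX[-1]
$$
is a retraction.
\end{proof}

The next lemma is classical.

\begin{lemma}\label{lem:phi}
Let $f\colon C\to X$ be a morphism from a smooth connected complex projective curve to a principally polarized abelian variety of dimension $g$.
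If $f_*[C]=m\cdot\theta_{g-1}$, then $\phi_f=\pm m$.
\end{lemma}

\begin{proof}
Up to sign, $\phi_f$ is the differential of
$$
X^\vee\longrightarrow\operatorname{Pic}^0(C)\cong\operatorname{Alb}(C)\longrightarrow X\xrightarrow{\ \lambda\ }X^\vee .
$$
On lattices, the map $X^\vee\to X$ is, up to sign, the cap product $H^1(X,\Z)\to H_1(X,\Z)$ with $f_*[C]$.
For a symplectic basis $a_i,b_i$ of $H_1(X,\Z)$, the class $\theta_{g-1}$ is Poincar\'e dual to $\pm\sum a_i\wedge b_i$.
Cap product with it is therefore $\pm\lambda^{-1}$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:curves}}

Let $\cA_g$ be the moduli stack of principally polarized abelian varieties over $\Z$.
It is a Deligne--Mumford stack, smooth and of finite type over $\Z$, with irreducible complex fiber \cite[Chapter I]{FC}.
Hence it is irreducible.
It has only countably many closed subsets, so a very general complex $(X,\Theta)$ lies over its generic point.

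Every curve on $X$ has as its class an integer multiple of $\theta_{g-1}$.
After replacing the given cycle by a suitable component, we may thus assume that $m\cdot\theta_{g-1}$, with $p\nmid m$, is the class of an integral curve.
Let $f_0\colon C\to X$ be its normalization.
By Lemma \ref{lem:phi}, $\phi_{f_0}=\epsilon m$ for a sign $\epsilon$.

Stable maps of fixed genus and degree to the fibers of a projective morphism form an algebraic stack which is proper over the base, also in mixed characteristic \cite[Theorem 2.8, \S2.5, \S2.7]{AO}.
We apply this to the universal abelian scheme over $\cA_g$, with the genus and degree of $f_0$.
Let $\cM$ be the closed substack of stable maps $f$ with $\phi_f=\epsilon m$.
The morphism $\cM\to\cA_g$ is proper, and $f_0$ shows that its image contains the generic point.
So it is surjective.

Now let $S\to\cA_g$ classify the given abelian scheme.
Then $\cM\times_{\cA_g}S\to S$ is proper and surjective.
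By Chow's lemma \cite[Theorem 1.1]{Olsson}, a separated algebraic stack of finite type over $S$ receives a proper surjection from a quasi-projective $S$-scheme.
Take such a cover of $\cM\times_{\cA_g}S$, and let $B$ be a reduced irreducible component of it which dominates $S$.
Then $B\to S$ is proper and surjective, and over $B$ there is a stable map $f$ with $\phi_f=\epsilon m$.
Since $m$ is invertible on $B$, Lemma \ref{lem:retraction} gives a retraction.
\qed

\section{Construction of a family without retractions}

In this section we work over $\Fb$.
We denote the coordinates of $\PP^p$ by $x_0,\dots,x_p$ and put $x\coloneqq(x_1,\dots,x_p)$.

\subsection{A Koszul class on $\PP^p$}

An exact sequence $0\to N\to V\to Q\to0$ of vector bundles has a Koszul complex
$$
K(V\to Q)\coloneqq\bigl[\Lambda^pV\to\Lambda^{p-1}V\otimes Q\to\dots\to V\otimes\Sym^{p-1}Q\to\Sym^pQ\bigr],
$$
which we place in degrees $-p,\dots,0$.
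The inclusion
\begin{equation}\label{eq:koszul}
\Lambda^pN[p]\longrightarrow K(V\to Q)
\end{equation}
is a quasi-isomorphism in any characteristic.
Indeed, locally $V=N\oplus Q$, and the Koszul complex $\Lambda^\bullet Q\otimes\Sym Q$ of a polynomial ring is exact in positive total degree.

On $\PP^p$, we take $V\coloneqq\OO^{\oplus p}\oplus\OO(-1)$ and define $N$ by the exact sequence
$$
0\longrightarrow N\longrightarrow V\xrightarrow{\ (u,a)\,\mapsto\, x\cdot u+x_0^2a\ }\OO(1)\longrightarrow0 .
$$
Then $N$ has rank $p$ and $\Lambda^pN\cong\OO(-2)$.
The inclusion of the last term of $K'\coloneqq K(V\to\OO(1))$ is a morphism $\kappa\colon\OO(p)\to K'$.
By \eqref{eq:koszul}, we may view it as a class
$$
\kappa\in \Hom(\OO(p),\OO(-2)[p])=H^p(\PP^p,\OO(-p-2)).
$$

\begin{lemma}\label{lem:kappa}
The class $\kappa$ is nonzero.
\end{lemma}

\begin{proof}
Up to sign, $\kappa$ is the image of $1\in H^0(\PP^p,\OO)$ under the $p$ successive connecting maps of the exact sequence
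$$
0\to\OO(-p-2)\to(\Lambda^pV)(-p)\to\dots\to(\Lambda^2V)(-2)\to V(-1)\to\OO\to0 .
$$
The kernel of the $i$-th of these maps is a quotient of $H^{i-1}(\PP^p,(\Lambda^iV)(-i))$.
This group vanishes, because $i-1<p$ and $(\Lambda^iV)(-i)$ is a sum of line bundles of negative degree.
\end{proof}

The following known fact (cf.\ \cite{Hochster,Smith,Bhatt}) shows that no proper cover kills $\kappa$.

\begin{lemma}\label{lem:injective}
Let $n\geq1$ and let $\tau\colon B\to\PP^n$ be a proper surjective morphism of varieties over $\Fb$.
Then $\tau^*\colon H^n(\PP^n,\OO(-d))\to H^n(B,\tau^*\OO(-d))$ is injective for all $d$.
\end{lemma}

\begin{proof}
The graded $\Fb[x_0,\dots,x_n]$-module $M=\bigoplus_dH^n(\PP^n,\OO(-d))$ has as a basis the monomials whose exponents are all negative.
The kernel $M'$ of $\tau^*$ is a graded submodule, and it is stable under Frobenius.
Suppose that $M'\neq0$.
Multiplying a nonzero homogeneous element by a suitable monomial, we find $(x_0\cdots x_n)^{-1}\in M'$.
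Then $(x_0\cdots x_n)^{-p^r}\in M'$ for all $r$, and these elements generate $M$.
Hence $\tau^*=0$ for all $d$.

Let $T$ be the cone of $\OO\to R\tau_*\OO_B$.
It follows that $H^{n-1}(\PP^n,T(-d))$ surjects onto $H^n(\PP^n,\OO(-d))$.
The sheaves $\cH^j(T)$ are coherent, and they vanish for $j<0$ because $\OO\to\tau_*\OO_B$ is injective.
Thus, for $d>n$,
\begin{equation}\label{eq:growth}
\binom{d-1}{n}\leq\sum_{j=0}^{n-1}h^{n-1-j}\bigl(\PP^n,\cH^j(T)(-d)\bigr).
\end{equation}
For a coherent sheaf $\mathcal G$ and $d\gg0$, the space $H^i(\mathcal G(-d))$ is Serre dual to $H^0(\mathcal Ext^{n-i}(\mathcal G,\omega_{\PP^n})(d))$.
If $i<n$, this $\mathcal Ext$ sheaf is torsion, so $h^i(\mathcal G(-d))=O(d^{n-1})$.
This contradicts \eqref{eq:growth} for large $d$.
\end{proof}

\subsection{The abelian scheme over $\PP^p$}

Let $E$ be a supersingular elliptic curve which is defined over $\mathbb F_p$.
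Its Frobenius endomorphism $F$ has kernel $\alpha_p$.
As in \cite{MB}, the surface $E^2$ has a polarization with kernel $\alpha_p^2$.
To see this, recall that the degree on $\End(E)$ reduces modulo $p$ to the norm of $\End(E)/(F)\cong\mathbb F_{p^2}$.
So there is some $b\in\End(E)$ of degree $cp-1$, with $c\geq1$.
The Hermitian matrix
$$
\begin{pmatrix}p&bF\\ \overline{bF}&cp\end{pmatrix}
$$
is positive definite of determinant $p$, and hence defines a polarization of degree $p^2$.
All its entries kill $\alpha_p$, so its kernel is $\alpha_p^2$.

Taking $p$ copies, we get an ample line bundle $L$ on $Y\coloneqq E^{2p}$ whose polarization $\lambda_L$ has kernel $H\cong\alpha_p^{2p}$.
In terms of the $2p$-dimensional vector space $W\coloneqq\Hom(H,\mathbb G_a)$, we have
$$
H=\Spec\bigl(\Sym W/(w^p:w\in W)\bigr)\qquad\text{and}\qquad\Lie H=\Lie Y=W^\vee .
$$
The commutator pairing $H\times H\to\mathbb G_m$ of $L$ has the following properties, over any algebraically closed extension field \cite[\S23]{Mumford}:
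\begin{enumerate}
\item it identifies $H$ with its Cartier dual $H^D$;\label{item:perfect}
\item every subgroup scheme of order $p$ is isotropic;\label{item:prime}
\item $L$ descends to $Y/G$ for every isotropic subgroup scheme $G\subset H$.\label{item:descent}
\end{enumerate}
By \eqref{item:perfect}, the differential $W^\vee\to W$ of $H\to H^D$ is a nondegenerate bilinear form on $W^\vee$.
A subgroup scheme $G\subset H$ has height one, so the induced map $G\to G^D$ vanishes if and only if its differential does.
In other words, $G$ is isotropic if and only if $\Lie G$ is.
Every line in $W^\vee$ is the Lie algebra of a subgroup scheme of order $p$, so the form is alternating by \eqref{item:prime}, also for $p=2$.
We transport it to $W$ and choose a symplectic basis.
Then $W\otimes\OO=\OO^{\oplus p}\oplus\OO^{\oplus p}$, with the form $\langle(u,v),(u',v')\rangle=u\cdot v'-u'\cdot v$.

\begin{lemma}\label{lem:lagrangian}
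The map $j\colon V\to W\otimes\OO$, $(u,a)\mapsto(u,ax)$, embeds $N$ as a Lagrangian subbundle.
\end{lemma}

\begin{proof}
Suppose that $(u,a)$ lies in a fiber of $N$ and $j(u,a)=0$.
Then $u=0$, $ax=0$ and $ax_0^2=0$, so $a=0$.
Hence $N$ is embedded as a subbundle of rank $p$.
For local sections $(u,a)$ and $(u',a')$ of $N$, we have
\[
\langle j(u,a),j(u',a')\rangle=a'(x\cdot u)-a(x\cdot u')=-x_0^2aa'+x_0^2aa'=0.\qedhere
\]
\end{proof}

With $Q\coloneqq(W\otimes\OO)/N$, we obtain a commutative diagram of vector bundles with exact rows:
\begin{equation}\label{eq:diagram}
\begin{CD}
0@>>>N@>>>V@>>>\OO(1)@>>>0\\
@.@|@VV{j}V@VVV@.\\
0@>>>N@>>>W\otimes\OO@>>>Q@>>>0 .
\end{CD}
\end{equation}
The surjection $W\otimes\OO\to Q$ defines a finite flat subgroup scheme
$$
G\coloneqq\Spec_{\PP^p}\bigl(\Sym Q/(y^p:y\in Q)\bigr)\subset H\times\PP^p
$$
of order $p^p$.
Our family is the quotient
$$
q\colon Y\times\PP^p\longrightarrow\cX\coloneqq(Y\times\PP^p)/G .
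$$

\begin{lemma}\label{lem:principal}
The abelian scheme $\cX\to\PP^p$ admits a principal polarization.
\end{lemma}

\begin{proof}
The bundle $\Lie G=Q^\vee$ is the annihilator of $N$, so it is Lagrangian by Lemma \ref{lem:lagrangian}.
By \eqref{item:descent}, $L$ descends on each geometric fiber to an ample line bundle $L'$.
The polarization $\lambda_{L'}$ has degree $p^{2p}/(p^p)^2=1$.

It remains to see that these polarizations form a family.
Since $G\subset H\times\PP^p$, we can write $\lambda_L=\mu\circ q$ over $\PP^p$.
The dual map $\mu^\vee\colon Y\times\PP^p\to\cX^\vee$ equals $\lambda_{L'}\circ q$ on each geometric fiber.
So it kills the generic fiber of $G$, and hence all of $G$ by flatness.
The induced map $\cX\to\cX^\vee$ is $\lambda_{L'}$ on each geometric fiber.
\end{proof}

\subsection{Proof of Theorem \ref{thm:family}}

Let $\tau\colon B\to\PP^p$ be a proper surjective morphism of varieties.
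We pull back all of the above to $B$ without changing notation, and write $\pi\colon\cX\to B$ for the projection.
Note that \eqref{eq:koszul} and \eqref{eq:diagram} are compatible with this base change.

\begin{lemma}\label{lem:fourier}
The derived dual $D\coloneqq(R\pi_*\OO_\cX)^\vee$ is isomorphic to the Koszul complex
\begin{equation}\label{eq:D}
\Lambda^\bullet W\otimes\bigl(\Sym Q/(y^p:y\in Q)\bigr)
\end{equation}
of the map $W\otimes\OO_B\to Q$, where $\Lambda^iW$ is placed in degree $-i$.
\end{lemma}

\begin{proof}
Let $e$ be the zero section of $\cX$ and put $\omega\coloneqq e^*\Omega^{2p}_{\cX/B}$.
We identify $\cX$ with $\cX^\vee$ by Lemma \ref{lem:principal}.
The normalized Poincar\'e bundle $\mathcal P$ on $\cX\times_B\cX$ satisfies
$$
R\mathrm{pr}_{2*}\mathcal P\cong e_*\omega^{-1}[-2p];
$$
see \cite[\S13]{Mumford} over a field, and \cite[\S1]{Mukai} or \cite[Lemme 1.2.5]{Laumon} over a base.
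Base change along $e$ gives $R\pi_*\OO_\cX\cong Le^*e_*\omega^{-1}[-2p]$.
By Serre duality,
$$
D\cong R\pi_*\OO_\cX\otimes\omega[2p]\cong Le^*e_*\OO_B .
$$
Let $e_Y$ be the zero section of $Y\times B$.
Since $e=q\circ e_Y$ and $q$ is flat with kernel $G$, we get $D\cong Le_Y^*\OO_G$.
This is the direct image on $B$ of $\OO_{\{0\}\times B}\otimes^L_{\OO_{Y\times B}}\OO_G$.

Lift a basis of $W\subset\OO_H$ to local coordinates of $Y$ at $0$.
Their Koszul complex resolves $\OO_{\{0\}\times B}$ in a neighborhood of $G$.
Its tensor product with $\OO_G$ is \eqref{eq:D}.
\end{proof}

The complex \eqref{eq:D} is a direct sum of subcomplexes according to the total degree, in which $W$ and $Q$ both have degree one.
We consider the summand $\overline K$ of total degree $p$.
Let $K\coloneqq K(W\otimes\OO_B\to Q)$, and let $I\subset\Sym^pQ$ be the subbundle spanned by $p$-th powers of local sections of $Q$.
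Then $\overline K$ is obtained from $K$ by dividing the last term by $I$.
This gives an exact triangle
$$
I\xrightarrow{\ \iota\ }K\longrightarrow\overline K\xrightarrow{\ \delta\ }I[1].
$$
By \eqref{eq:koszul}, $K$ has cohomology only in degree $-p\leq-2$.
Hence $\delta$ is an isomorphism on $\cH^{-1}$.

Assume now that $\cX\to B$ admits a retraction.
All $R^i\pi_*\OO_\cX$ are locally free, so the dual of the retraction is a morphism $\cH^{-1}(D)[1]\to D$ which is the identity on $\cH^{-1}$.
Passing to the direct summand $\overline K$, we get a morphism $s\colon\cH^{-1}(\overline K)[1]\to\overline K$ with the same property.
Then $\delta\circ s$ is an isomorphism.
Since $\iota[1]\circ\delta=0$, we conclude that $\iota=0$ in the derived category of $B$.

Diagram \eqref{eq:diagram} induces a map of complexes $K'\to K$.
It is a quasi-isomorphism by \eqref{eq:koszul}, because both rows have the same kernel $N$.
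In degree zero it is the map $\Sym^p(\tau^*\OO(1))\to\Sym^pQ$.
This map has image in $I$, since its source is locally generated by a $p$-th power.
Thus the composition
$$
\tau^*\OO(p)\xrightarrow{\ \tau^*\kappa\ }K'\xrightarrow{\ \sim\ }K
$$
factors through $\iota$, and so $\tau^*\kappa=0$.
This contradicts Lemmas \ref{lem:kappa} and \ref{lem:injective}.
\qed

\section{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $p\leq(k+1)/2$ be a prime, so that $2p\leq k+1\leq g$.
\smallskip

\textbf{Step 1.} The case $g=2p$ and $k=2p-1$.

Suppose that $p\nmid m$.
By Theorem \ref{thm:curves}, the family of Theorem \ref{thm:family} would acquire a retraction on some proper cover of $\PP^p$, which is impossible.
\smallskip

\textbf{Step 2.} The general case.

The relative Hilbert scheme of the universal family has countably many components, each proper over the base.
So $m\cdot\theta_k$, being algebraic on a very general member, is algebraic on every complex principally polarized abelian variety of dimension $g$.
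We apply this to a product $X_1\times X_2\times X_3$, where $X_1$ is very general and
$$
\dim X_1=2p,\qquad\dim X_2=k+1-2p,\qquad\dim X_3=g-k-1 .
$$
The restriction of $\theta_k$ to $X_1\times X_2\times\{0\}$ is $\sum_i\theta_i(X_1)\times\theta_{k-i}(X_2)$.
Under pushforward to $X_1$, only the term with $k-i=\dim X_2$ survives, and it maps to $\theta_{2p-1}(X_1)$.
Both operations preserve algebraic classes.
Hence $m\cdot\theta_{2p-1}$ is algebraic on $X_1$, and $p\mid m$ by Step 1.
\end{proof}

\begin{remark}
Theorem \ref{thm:main} formally implies that $p\mid m$ for all primes $p\leq\min(k,g/2)$.
Indeed, for $p\leq k<2p-1$ we have $[\Theta]^{2p-1-k}\cdot\theta_k=\frac{(2p-1)!}{k!}\,\theta_{2p-1}$, and this coefficient is prime to $p$.
\end{remark}

\begin{remark}
Our argument bypasses the combinatorial theorems of \cite{ES} and does not reprove them.
Nor does it address the results of \cite{EGFS} on matroidal families and cubic threefolds.
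\end{remark}

\end{document}
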